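\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mn}{\mathsf{n}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Li}{Li}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\begin{document}
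\title[Simple closed geodesics for large genus]{Simple closed geodesics on arbitrary hyperbolic surfaces for large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the number of simple closed geodesics of length at most $L$ on a closed hyperbolic surface of genus $g$, uniformly over moduli space. The bound is $O(ge^L/L^3)$. This order is optimal for $L$ up to a constant times $\sqrt g$, and beyond that scale the bound gains a decaying factor. It follows that on every closed hyperbolic surface, most closed geodesics of length much greater than $\sqrt g$ are non-simple. This proves a conjecture of Dozier--Sapir, without their hypotheses on the spectral gap and the systole.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\M_g$ be the moduli space of closed oriented hyperbolic surfaces of genus $g\geq 2$. For $X\in\M_g$, write $N(X,L)$ for the number of unoriented primitive closed geodesics of length at most $L$, and $N^s(X,L)$ for the number of simple ones among them. When $X$ is fixed and $L\to\infty$, the first count is asymptotic to $e^L/(2L)$, while the second grows like $L^{6g-6}$ by Mirzakhani \cite{Mirz08}. So simple geodesics eventually become rare, and one may ask at which length this happens.

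The birthday problem suggests the answer $\sqrt g$. For Weil--Petersson random surfaces this was conjectured by Lipnowski--Wright \cite{LW} and proved by Wu--Xue \cite{WX}. For individual surfaces, Dozier--Sapir \cite[Theorem 1.1]{DS} proved that most closed geodesics are non-simple once $L>C\sqrt g\log g$, where $C$ depends on lower bounds for the spectral gap and the systole. They conjectured that the factor $\log g$ can be removed \cite[Conjecture 1.2]{DS}, and they raised the possibility that neither lower bound is needed. We prove both statements by counting simple geodesics directly. Put
\[
\Phi_g(L)=\min\left\{\frac{L^2}{g},\ \frac{L}{g^{1/3}}\right\}.
\]

\begin{theorem}\label{mt-1}
There are universal constants $C,c>0$ such that the following hold for all $g\geq2$.
\begin{enumerate}
\item For every $X\in\M_g$ and every $L\geq1$,
\[
N^s(X,L)\leq C\,\frac{g\,e^L}{L^3}\,e^{-c\,\Phi_g(L)}.
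\]
\item For every $1\leq L\leq c\sqrt g$, some $X\in\M_g$ satisfies
\[
N^s(X,L)\geq c\,\frac{g\,e^L}{L^3}.
\]
\end{enumerate}
\end{theorem}

\begin{rem*}
The standard uniform bounds count all closed geodesics. They have order $ge^L$ in \cite[Section 6.6]{Buser}, and order $ge^L/L$ in \cite{WX} under a mild condition on the systole. For $\sqrt g\leq L\leq g^{2/3}$ the last factor in Part (1) is the Gaussian tail of the birthday problem. We do not prove a matching lower bound when $L$ is much greater than $\sqrt g$, and we do not expect the term $L/g^{1/3}$ to be optimal.
\end{rem*}

The conjecture follows by comparing Theorem \ref{mt-1} with the prime geodesic theorem.

\begin{theorem}\label{mt-2}
There are universal constants $C,c>0$ such that for all $g\geq 2$, $X\in\M_g$ and $L>0$,
\[
N^s(X,L)\leq C\,e^{-c\,\Phi_g(L)}\,N(X,L).
\]
In particular, for each $\epsilon>0$ there is a constant $A$, depending only on $\epsilon$, such that $N^s(X,L)\leq\epsilon N(X,L)$ whenever $L\geq A\sqrt g$.
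\end{theorem}

\begin{proof}
By Lemma \ref{l-pgt} below there is a universal $A_0\geq1$ such that $N(X,L)\geq e^L/(4L)$ for $L\geq A_0\sqrt g$. In this range $g/L^3\leq 1/L$, so the inequality follows from Theorem \ref{mt-1}. For $L<A_0\sqrt g$ we have $\Phi_g(L)\leq A_0^2$, and it suffices to enlarge $C$. Finally, $\Phi_g(L)\geq A$ when $A\geq1$ and $L\geq A\sqrt g$.
\end{proof}

\begin{rem*}
\begin{enumerate}
\item The scale $\sqrt g$ cannot be lowered. On a Weil--Petersson random surface, most closed geodesics of length much less than $\sqrt g$ are simple \cite{WX}.
\item The proof also shows that on any $X\in\M_g$, a geodesic segment of length $L$ with Liouville-random initial vector is simple with probability at most $Ce^{-c\Phi_g(L)}$. See the remark after Proposition \ref{p-norm}. A birthday bound for non-backtracking walks on regular graphs of fixed degree, answering a question of Alon and Peres, is due to Dozier \cite{Doz}.
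\end{enumerate}
\end{rem*}

The first appearance of non-simple geodesics has been studied in detail on random surfaces; see \cite{MP,NWX,HSWX,Huang}. He--Shen--Wu--Xue \cite{HSWX} produce a short figure-eight geodesic by a second moment computation. Where general counting bounds are too weak for the pairs that occur, they use the McShane--Mirzakhani identity \cite{Mirz07} as a counting tool. Our argument, on a single surface, loosely resembles theirs. A second moment is taken over pairs of geodesic segments. We also use the mechanism behind the identity: directions that produce their first self-intersection at different times form disjoint sets (compare \cite{McS,LT}).

Several ideas are borrowed. Counting pairs of paths by their last meeting is standard for random walks \cite{LPS}, and we use it in the form of Kac's lemma \cite{Kac}. We also use Khas'minskii's moment argument \cite{Kha} and Nash's passage from $L^1$ to $L^2$ bounds \cite{Nash}.

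\medskip
\noindent\textbf{Strategy on the proof of Theorem \ref{mt-1}.}
Part (2) is obtained by gluing about $g/L^2$ surfaces of genus about $L^2$, each found with Mirzakhani's integration formula.

For Part (1), let $K_t$ be the operator on $L^2(X)$ that sums a function over the endpoints of simple geodesic segments of length $t$, with weight $e^{-t}$. Simple closed geodesics of length about $L$ are counted by the diagonal of $K_L$. We prove two estimates, uniformly in $X$:
\begin{align}
\|K_tf\|_2&\leq\theta\|f\|_2+\frac{C_\theta}{t}\|f\|_1 &&\text{for each $\theta>0$ and large $t$},\label{i-1}\\
\|K_t\|&\leq Ce^{-c\Phi_g(t)}.\label{i-2}
\end{align}
The first says that simple segments of length $t$ must spread over an area of order $t^2$. It replaces the mixing used in \cite{DS}, and it gives the factor $g/L^3$. The second gives the decay.

Both come from one dichotomy. Take a segment of length $s$, branch off from it at a random time, and follow the branch for a time $T$.
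\begin{itemize}
\item Suppose that many branches return close to the segment. A return has a definite chance of creating a crossing, and a geodesic has only one first crossing. Hence such segments are simple with probability $O(e^{-cs/T})$ (Proposition \ref{p-many}).
\item Suppose that few branches return. Then the branches sweep out an area of order $sT$ (Proposition \ref{p-few}). This is impossible when $sT$ is much greater than $g$. In general, integrating it over the segment gives the term $\|f\|_1$ in \eqref{i-1}.
\end{itemize}

\medskip
\noindent\textbf{Notations.}
We write $f\prec h$, $h\succ f$ or $f=O(h)$ if $|f|\leq Ch$ for a universal constant $C$, and $f\asymp h$ if $f\prec h\prec f$. The letters $C,c$ without subscripts denote positive universal constants that may change from line to line. Lebesgue measure on $\R$ is written $|\cdot|$, and $\|\cdot\|$ is the operator norm on $L^2(X)$.

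\medskip
\noindent\textbf{Plan of the paper.}
Section \ref{s-pre} collects the background and fixes coordinates. Section \ref{s-low} proves Part (2) of Theorem \ref{mt-1}. Section \ref{s-upp} proves \eqref{i-1} and \eqref{i-2} and deduces Part (1).

\section{Preliminaries}\label{s-pre}
Throughout, $X=\Gamma\backslash\HH\in\M_g$, where $\HH$ is the upper half-plane and $\Gamma\subset G=\mathrm{PSL}_2(\R)$. Functions on $X$ are identified with $\Gamma$-invariant functions on $\HH$.

\subsection{Injectivity radius}
If $\gamma\in\Gamma\setminus\{1\}$ has translation length $\ell$ and $z$ is at distance $\rho$ from its axis, then
\begin{equation}\label{e-disp}
\sinh\tfrac12\dist(z,\gamma z)=\sinh\tfrac\ell2\,\cosh\rho .
\end{equation}
Hence the injectivity radius satisfies
\begin{equation}\label{e-lip}
\sinh\inj(y)\leq e^{\dist(x,y)}\sinh\inj(x).
\end{equation}
By the collar theorem \cite[Theorem 4.1.6]{Buser}, the set $\{\sinh\inj\leq1\}$ lies in the union of at most $3g-3$ disjoint collars, whose cores have length at most $2\operatorname{arcsinh}1$. In a collar with core of length $\ell$, at distance $\rho$ from the core, we have $\inj\asymp\ell\cosh\rho\prec1$. The area element there is $\ell\cosh\rho\,d\rho\,d\vartheta$, with $\vartheta\in\R/\mathbb Z$.

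\begin{lemma}\label{l-inj}
\begin{enumerate}
\item A ball of radius $\rho$ centered at $x\in\HH$ contains at most $C_\rho(1+1/\inj(x))$ points of any $\Gamma$-orbit, where $C_\rho$ depends only on $\rho$.
\item For $L\geq1$, the integral of $1+1/\inj$ over $\{x\in X;\ \inj(x)\geq e^{-L}\}$ is $O(gL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements that move a point $z$ by at most $1$ lie in a cyclic group, by the collar theorem. By \eqref{e-disp} there are $O(1+1/\inj(z))$ of them. Covering the ball by sets of diameter $1$ and using \eqref{e-lip} gives (1).

For (2), the integrand is bounded outside the collars. A collar contributes at most a constant times the length of the set of $\rho$ with $e^{-L}\prec\ell\cosh\rho\prec1$. This length is $O(L)$.
\end{proof}

\subsection{Two counting results on closed geodesics}
The collar theorem and \cite[Lemma 6.6.4]{Buser} give
\begin{equation}\label{e-buser}
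N(X,L)\prec ge^L .
\end{equation}
For a lower bound we use an effective prime geodesic theorem. Let $\Li(t)=\int_2^tdx/\log x$.

\begin{theorem}[{\cite[Theorem 2]{WX}}]\label{t-WX}
For all $X\in\M_g$ and $t>2$,
\begin{align*}
2N(X,\log t)={}&\Li(t)+\sum_j\Li(t^{s_j})\\
&+O\left(g\frac{t^{5/6}}{\log t}+g\frac{t^{2/3}}{\log t}\max\Big\{0,\log\frac1{\sys(X)\,t^{1/6}}\Big\}\right).
\end{align*}
The sum runs over the Laplace eigenvalues $s_j(1-s_j)\in(0,\frac14]$, with $s_j\geq\frac12$.
\end{theorem}

\begin{lemma}\label{l-pgt}
If $L\geq6\log g+C$, then $N(X,L)\geq e^L/(4L)$ for every $X\in\M_g$.
\end{lemma}

\begin{proof}
If $\sys(X)\geq\varepsilon:=e^{-2L}$, this follows from Theorem \ref{t-WX}.

Otherwise, cut $X$ along its simple closed geodesics of length less than $\varepsilon$. We lengthen each boundary component by Thurston's strip construction \cite{Thu,PT}. Attach funnels, and insert a hyperbolic strip along a complete simple geodesic with both ends in the funnel of that component. Collapsing the strip is $1$-Lipschitz, so no closed geodesic becomes shorter. The other boundary lengths do not change. Thus we can make all boundary lengths equal to $\varepsilon$ and reglue, obtaining $X'\in\M_g$ with $\sys(X')\geq\varepsilon$.

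By the collar theorem, a closed geodesic of $X'$ of length at most $L$ does not cross the gluing curves. Its homotopy class therefore has length at most $L$ in $X$. Hence $N(X,L)\geq N(X',L)\geq e^L/(4L)$.
\end{proof}

\subsection{Weil--Petersson volumes}
Let $V_{h,n}(x_1,\dots,x_n)$ be the Weil--Petersson volume of the moduli space $\M_{h,n}(x_1,\dots,x_n)$ of genus $h$ surfaces with the given boundary lengths. Put $V_{h,n}=V_{h,n}(0,\dots,0)$. We need three facts.

First, by Mirzakhani's integration formula \cite[Theorem 7.1]{Mirz07}, for $h>2$ the average over $\M_{h,2}(1,1)$ of the number of interior non-separating simple closed geodesics of length at most $L$ is
\begin{equation}\label{e-mirz}
\frac{1}{2V_{h,2}(1,1)}\int_0^LV_{h-1,4}(1,1,x,x)\,x\,dx .
\end{equation}
Second, $V_{h,2}/V_{h-1,4}=1+O(1/h)$ by \cite[Theorem 3.5]{Mirz13}. Third, by \cite[Lemma 20]{NWX} there is a constant $c(n)$ such that
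\begin{equation}\label{e-vol}
1-c(n)\frac{\sum x_i^2}{h}\leq\frac{V_{h,n}(x_1,\dots,x_n)}{V_{h,n}}\prod_{i=1}^n\frac{x_i/2}{\sinh(x_i/2)}\leq1 .
\end{equation}

\subsection{Geodesic flow and radial kernels}
Put
\[
\ma_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\qquad
\mn_\eta=\begin{pmatrix}1&\eta\\0&1\end{pmatrix},\qquad
\fB_\rho=\{\beta\in G;\ \dist(i,\beta i)<\rho\}.
\]
We identify $v\in G$ with the initial vector of the geodesic $\omega_v(t)=v\ma_ti=v(ie^{-t})$, so that $T^1X=\Gamma\backslash G$. Haar measure $dv$ is normalized to project to area. For a function $u$ on $X$ we write $u(v)=u(vi)$. The geodesics $\omega_{v\mn_\eta}(t)=v(\eta+ie^{-t})$ all have the same backward endpoint, and
\begin{equation}\label{e-horo}
\dist(\omega_v(t),\omega_{v\mn_\eta}(t))\leq|\eta|e^t .
\end{equation}

For $t\geq1$, let $p_t(x,y)=e^{-t}$ if $|\dist(x,y)-t|\leq2$, and $p_t(x,y)=0$ otherwise. Put $P_tf(x)=\int_\HH p_t(x,y)f(y)\,dy$. These operators are uniformly bounded on $L^1(X)$ and $L^2(X)$. For $t,t'\geq1$ we have $p_{t+t'}\prec p_t*p_{t'}$, where $*$ denotes composition of kernels on $\HH$.

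On a complete hyperbolic surface, the mean over circles of radius $\rho$ is a function of the Laplacian (see \cite[Chapter 1]{Iwa}). At the spectral parameter $\lambda=\nu(1-\nu)$ its value is
\[
\varphi_\lambda(\rho)=\frac1{2\pi}\int_0^{2\pi}(\cosh\rho+\sinh\rho\cos\vartheta)^{-\nu}\,d\vartheta .
\]
For $\lambda\geq\frac14$ we have $|\varphi_\lambda(\rho)|\leq\varphi_{1/4}(\rho)\prec e^{-\rho/4}$. For $0\leq\nu\leq\frac12$, a pointwise bound and H\"older's inequality give
\[
e^{-\nu\rho}\leq\varphi_\lambda(\rho)\leq\varphi_{1/4}(\rho)^{2\nu}\prec e^{-\nu\rho/2}.
\]
So the multiplier $\widehat p_t(\lambda)$ of $P_t$ is $O(e^{-t/4})$ in the first case and $O(e^{-\nu t/2})$ in the second.

\begin{lemma}\label{l-slow}
Let $u=P_tf$ with $f\in L^2(X)$, and let $\beta\in\fB_\rho$ with $\rho\geq1$. Then
\[
\int_{\Gamma\backslash G}|u(v\beta)-u(v)|^2\,dv\prec\frac\rho t\,\|f\|_2^2 .
\]
\end{lemma}

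\begin{proof}
Let $\rho'=\dist(i,\beta i)$. The left side is the quadratic form in $f$ with multiplier $2\widehat p_t(\lambda)^2(1-\varphi_\lambda(\rho'))$. This is $O(e^{-t/2})$ for $\lambda\geq\frac14$, and $O(\nu\rho e^{-\nu t})$ for $\lambda<\frac14$. Both are $O(\rho/t)$.
\end{proof}

\begin{lemma}\label{l-thin}
Let $X(\iota)=\{x\in X;\ \inj(x)<\iota\}$. If $R\geq1$, $e^{R+2}\sinh\iota<1$ and $t\geq R+1$, then $\|\one_{X(\iota)}P_t\|\prec e^{-R/4}$.
\end{lemma}

\begin{proof}
By \eqref{e-lip}, a path of length at most $R+2$ starting in $X(\iota)$ stays in one collar. So $\one_{X(\iota)}P_R$ is a direct sum of compressions of the operators $P_R$ on complete hyperbolic cylinders. The spectrum of such a cylinder is $[\frac14,\infty)$, hence $\|\one_{X(\iota)}P_R\|\prec e^{-R/4}$. Now use $p_t\prec p_R*p_{t-R}$.
\end{proof}

\section{Lower bound}\label{s-low}
The following is Part (2) of Theorem \ref{mt-1}.

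\begin{proposition}\label{p-low}
If $1\leq L\leq c\sqrt g$, then $N^s(X,L)\succ ge^L/L^3$ for some $X\in\M_g$.
\end{proposition}

\begin{proof}
Let $h=\lceil AL^2\rceil$, where $A$ is a large universal constant. By \eqref{e-vol} and the estimate for $V_{h,2}/V_{h-1,4}$, the average \eqref{e-mirz} is
\[
\succ\int_0^L\frac{\sinh^2(x/2)}{x}\,dx\succ\frac{e^L}{L}.
\]
Choose $Y\in\M_{h,2}(1,1)$ that attains at least the average.

For small $c$ we have $h\leq g-2$, so $m=\lfloor(g-2)/h\rfloor\succ g/L^2$. Glue $m$ copies of $Y$ and one surface from $\M_{g-1-mh,2}(1,1)$ in a ring. The result has genus $g$, and it has $\succ me^L/L$ simple closed geodesics of length at most $L$.
\end{proof}

\section{Upper bound}\label{s-upp}
The goal of this section is the following estimate, which implies Part (1) of Theorem \ref{mt-1}.

\begin{theorem}\label{t-window}
There is a universal $L_0$ such that, for all $X\in\M_g$ and $L\geq L_0$,
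\[
N^s(X,L+1)-N^s(X,L)\prec\frac{g\,e^L}{L^3}\,e^{-c\Phi_g(L)} .
\]
\end{theorem}

A compact geodesic segment in $\HH$ is called \emph{simple} if it projects injectively to $X$.

\begin{definition}
For $t\geq1$ and $x,y\in\HH$, let $k_t(x,y)=e^{-t}$ if some simple segment of length $t$ has its endpoints at distance less than $1$ from $x$ and $y$ respectively. Otherwise let $k_t(x,y)=0$. Let $K_t$ be the operator on $L^2(X)$ with kernel $K_t(x,y)=\sum_{\gamma\in\Gamma}k_t(x,\gamma y)$.
\end{definition}

The kernel $k_t$ is symmetric and $\Gamma$-invariant, and $k_t\leq p_t$. A simple segment of length $t+t'$ splits into two simple segments. Integrating over the unit ball around the splitting point gives
\begin{equation}\label{e-sub}
k_{t+t'}\leq C_1\,k_t*k_{t'}\qquad(t,t'\geq1)
\end{equation}
for a universal constant $C_1\geq1$. Theorem \ref{t-window} rests on the next two propositions.

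\begin{proposition}\label{p-nash}
For each $\theta>0$ there are $t_0$ and $C_\theta$, depending only on $\theta$, such that for $t\geq t_0$ and $f\in L^2(X)$,
\[
\|K_tf\|_2\leq\theta\|f\|_2+\frac{C_\theta}{t}\|f\|_1 .
\]
\end{proposition}

\begin{proposition}\label{p-norm}
For all $t\geq1$ we have $\|K_t\|\prec e^{-c\Phi_g(t)}$.
\end{proposition}

\begin{rem*}
In polar coordinates, the proportion of directions at $x$ whose segment of length $t$ is simple is $\prec(K_t1)(x)$. Averaging over $x$, the Liouville probability of a simple segment is $\prec\|K_t\|$.
\end{rem*}

We now fix two universal constants. Choose $\beta$ uniformly in $\fB_{1/2}$. The forward endpoint of $\omega_\beta$ has bounded density on $\R$, and it is almost surely different from $0$ and $\infty$. So there are $D\geq1$ and an integer $n_0\geq1$ such that each of the following events has probability at most $\frac1{16}$:
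\begin{enumerate}
\item[(E1)] the forward endpoint of $\omega_\beta$ lies outside $[-D,D]$;
\item[(E2)] $\omega_\beta(t)$ is within distance $\frac12$ of the imaginary axis for some $t\geq n_0$.
\end{enumerate}

Until Lemma \ref{l-main} has been proved, $s$ and $T$ are integers satisfying
\begin{equation}\label{e-sT}
s\geq s_0\qquad\text{and}\qquad20\log s\leq T\leq s/20 .
\end{equation}
Here $s_0$ is a large universal constant. In particular, $T$ exceeds any universal constant that occurs below.

\subsection{Crossings and returns}
\begin{definition}
Let $v\in G$.
\begin{enumerate}
\item The geodesic $\omega_v$ has a \emph{crossing} at the real times $b\leq a$ if $\omega_v(a)=\gamma\omega_v(b)$ for some $\gamma\in\Gamma\setminus\{1\}$, and the two lines meet there at an angle in $[\pi/3,2\pi/3]$. Let $\zeta(v)$ be the infimum of $a$ over all crossings with $b\geq T$.
\item The geodesic $\omega_v$ \emph{returns} at the integer time $a$ if there are an integer $b\in[3T,a]$ and $\gamma\in\Gamma\setminus\{1\}$ with $\dist(\omega_v(a),\gamma\omega_v(b))\leq2D+1$.
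\item Let $\cS$ be the set of $v$ for which there is a simple segment of length $s$, along which $\inj\geq e^{-T/20}$, whose endpoints are within distance $5$ of $\omega_v(0)$ and $\omega_v(s)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l-stable}
Let $v\in\cS$, $0\leq a\leq s$ and $|\eta|\prec e^{-a}$. Then $\zeta(v\mn_\eta)\geq a-O(1)$. Moreover, $\inj(\omega_{v\mn_\eta}(t))\geq e^{-T/15}$ for $0\leq t\leq a$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the simple segment associated with $v$. For $0\leq t\leq a$, by \eqref{e-horo} and the exponential convergence of geodesics, the point $\omega_{v\mn_\eta}(t)$ is within distance $O(e^{-t}+e^{t-a})$ of $\sigma$. The second claim now follows from \eqref{e-lip}.

Suppose there is a crossing with both times in $[C,a-C]$, where $C$ is large. Near the crossing point, $\sigma$ and $\gamma\sigma$ are very close to two lines that meet at an angle between $\pi/3$ and $2\pi/3$. So $\sigma$ meets $\gamma\sigma$, which contradicts the simplicity of $\sigma$.
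\end{proof}

We study returns through matrix entries. For $v\in G$ and $\gamma\in\Gamma\setminus\{1\}$, write
\[
v^{-1}\gamma v=\begin{pmatrix}p&q\\ r&w\end{pmatrix},\qquad\tau=p+w>2 .
\]
Replacing $v$ by $v\mn_z$ leaves $r$ and $\tau$ unchanged, and it replaces $p,q,w$ by
\begin{equation}\label{e-conj}
p_z=p-rz,\qquad q_z=q+(p-w)z-rz^2,\qquad w_z=w+rz .
\end{equation}
Replacing $v$ by $v\ma_t$ multiplies $q$ by $e^t$ and $r$ by $e^{-t}$.

If $(b,\gamma)$ gives a return at time $a$, then $\ma_{-a}v^{-1}\gamma v\ma_b$ has bounded entries. That is,
\[
|p|\prec e^{(b-a)/2},\qquad|q|\prec e^{-(a+b)/2},\qquad|r|\prec e^{(a+b)/2},\qquad|w|\prec e^{(a-b)/2}.
\]
Since $b\leq a$, it follows that
\begin{equation}\label{e-ret}
\tau\prec e^{(a-b)/2},\qquad\tau|p|\prec1,\qquad\tau|r|\prec e^a,\qquad|pq|\prec e^{-a}.
\end{equation}
Call the return \emph{quick} if $\tau|r|\geq e^{a-T}$, and \emph{slow} otherwise. The next two lemmas show that a quick return lies next to an interval of crossings, and that slow returns are rare.

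\begin{lemma}\label{l-quick}
Suppose that $\omega_v$ has a quick return at time $a$. Then there is an interval $J\subset\R$ with
\[
\dist(0,J)\prec|J|\leq e^{-(a-T)}
\]
such that $\zeta(v\mn_z)\leq a+O(1)$ for all $z\in J$.
\end{lemma}

\begin{proof}
Let $J=\{z;\ \frac13\leq\tau p_z\leq\frac34\}$. Its length is $5/(12\tau|r|)$, and $\dist(0,J)\prec|J|$ by \eqref{e-ret}.

Let $z\in J$. Since $w_z=\tau-p_z$ and $\tau>2$, we have $p_z\asymp1/\tau$, $w_z\asymp\tau$, $p_z<w_z$ and $\frac14\leq p_zw_z\leq\frac34$. In the coordinates of $v\mn_z$, the line $\omega_{v\mn_z}$ is the imaginary axis, and its image under $\gamma$ has endpoints $p_z/r$ and $q_z/w_z$. As $q_zr=p_zw_z-1<0$, these endpoints have opposite signs. So the lines meet, at an angle whose cosine has absolute value $|2p_zw_z-1|\leq\frac12$.

The intersection point and its preimage under $\gamma$ have heights
\[
e^{-a'}=\frac{p_z}{|r|}\Big(\frac{1-p_zw_z}{p_zw_z}\Big)^{1/2}\asymp\frac1{\tau|r|},\qquad
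e^{-b'}=\frac{w_z}{|r|}\Big(\frac{1-p_zw_z}{p_zw_z}\Big)^{1/2}\asymp\frac\tau{|r|}.
\]
Thus there is a crossing at the times $b'\leq a'$. By \eqref{e-ret} we have $a'\leq a+O(1)$, and
\[
b'=\log(\tau|r|)-2\log\tau+O(1)\geq(a-T)-(a-b)-O(1)\geq T .\qedhere
\]
\end{proof}

\begin{lemma}\label{l-slowret}
Fix $v_0\in G$ and an integer $a\in[3T,s+T]$, and put $t=a-T$. Let $E_a$ be the set of $\eta\in\R$ such that $\omega_{v_0\mn_\eta}$ has a slow return at time $a$ and $\inj(\omega_{v_0\mn_\eta}(t))\geq e^{-T/15}$. Then $|E_a\cap I|\prec s^{-3}|I|$ for every interval $I$ with $|I|\geq e^{-t}$.
\end{lemma}

\begin{proof}
We may assume that $|I|=e^{-t}$ and that $I$ contains a point $\eta_0\in E_a$. Write $\omega_\eta=\omega_{v_0\mn_\eta}$.

\emph{Step 1: only $O(se^{T/15})$ elements $\gamma$ give a slow return at time $a$ for some $\eta\in I$.}
Take such a return $(b,\gamma)$, and use the entries of $\gamma$ with respect to $v_0\mn_\eta$. Let $\rho$ be the distance from $\omega_\eta(t)$ to the line $\gamma\omega_\eta$, and let $\gamma\omega_\eta(b_1)$ be the nearest point. Applying the inverse matrix to $ie^{-t}$ gives
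\[
\sinh\rho=|rwe^{-t}+pqe^t|,\qquad e^{-2b_1}=\frac{w^2e^{-2t}+q^2}{r^2e^{-2t}+p^2}.
\]
We have $\tau|r|<e^t$ and $|w|\leq\tau+|p|\prec\tau$. So \eqref{e-ret} gives $\rho\prec1$.

The denominator in the second formula is $O(1)$. By Cauchy--Schwarz and $pw-qr=1$, the product of the numerator and the denominator is at least $e^{-2t}$. Hence $b_1\leq t+O(1)$. The triangle inequality gives $|b_1-b|\leq T+O(1)$, so $b_1\geq0$.

By \eqref{e-horo}, it follows that $\dist(\omega_{\eta_0}(t),\gamma\omega_{\eta_0}(j))\prec1$ for some integer $j\in[0,t]$. Lemma \ref{l-inj} allows $O(e^{T/15})$ elements $\gamma$ for each $j$, and $t\leq s$.

\emph{Step 2: each $\gamma$ accounts for a proportion $O(e^{-14T/45})$ of $I$.}
Now let $p,q,r,w$ be the entries of $\gamma$ with respect to $v_0\mn_{\eta_0}\ma_t$. Write $\eta=\eta_0+ze^{-t}$ with $|z|\leq1$. By the last inequality in \eqref{e-ret}, a return at time $a$ forces $|p_zq_z|\prec e^{-T}$.

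By \eqref{e-conj}, $p_zq_z$ is a polynomial in $z$ of degree at most $3$. Its maximum modulus on $[-1,1]$ is $\asymp M_1M_2$, where
\[
M_1=\max\{|p|,|r|\},\qquad M_2=\max\{|q|,|p-w|,|r|\}.
\]
The determinant gives $1\leq M_1(M_1+2M_2)$. So $M_1M_2\geq\frac38$ if $M_1\leq\frac12$. If $M_2$ is small, then the matrix is within $O(M_2)$ of the identity, and therefore $M_2\succ\inj(\omega_{\eta_0}(t))\geq e^{-T/15}$. In all cases $M_1M_2\succ e^{-T/15}$.

For a polynomial $F$ of degree at most $3$, Remez's inequality says that the set $\{z\in[-1,1];\ |F(z)|\leq\varepsilon\}$ has measure $O((\varepsilon/\max_{[-1,1]}|F|)^{1/3})$. This proves the claim of Step 2.

The two steps give $|E_a\cap I|\prec se^{-T/5}|I|$, and $e^{-T/5}\leq s^{-4}$ by \eqref{e-sT}.
\end{proof}

\subsection{Estimates for segments with many returns}
We measure how often the branches of $\omega_v$ return by
\[
\Psi(v)=\sum_{a=3T}^{s}e^a\,\big|\{\eta;\ |\eta|\leq De^{-a},\ \omega_{v\mn_\eta}\text{ returns at some time in }[a,a+T]\}\big| .
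\]
Both $\Psi$ and $\cS$ are invariant under left multiplication by $\Gamma$.

\begin{proposition}\label{p-many}
For all $v_0\in G$ and $y>0$,
\[
\big|\{\eta\in[0,1);\ v_0\mn_\eta\in\cS,\ \Psi(v_0\mn_\eta)\geq y\}\big|\leq2e^{-cy/T}.
\]
\end{proposition}

\begin{proof}
Let $S=\{\eta\in[0,1);\ v_0\mn_\eta\in\cS\}$. For integers $a\in[3T,s]$, let $R_a$ be the set of $\eta\in\R$ such that $\dist(\eta,S)\leq De^{-a}$ and $\omega_{v_0\mn_\eta}$ returns at some time in $[a,a+T]$. Put $R_a=\emptyset$ for other $a$. We claim that for $0\leq a_0\leq s$ and every interval $I$ with $|I|\asymp e^{-a_0}$,
\begin{equation}\label{e-claim}
\sum_{a\geq a_0}|R_a\cap I|\prec Te^{-a_0}.
\end{equation}

The terms with $a<a_0+2T$ satisfy this trivially. Let $a\geq a_0+2T$ and $\eta\in R_a\cap I$, with a return at the time $a_1\in[a,a+T]$.

Suppose the return is slow. Since $a_1-T\leq a$, Lemma \ref{l-stable} shows that $\eta\in E_{a_1}$. By Lemma \ref{l-slowret}, all such points contribute $O(sT\cdot s^{-3}|I|)$ to the sum.

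Suppose the return is quick. Let $I'$ be the $e^{-a_0}$-neighborhood of $I$, and put
\[
Z_a=\{\eta'\in I';\ |\zeta(v_0\mn_{\eta'})-a|\leq2T\}.
\]
Lemma \ref{l-quick} gives an interval $J'=\eta+J$ with $\dist(\eta,J')\prec|J'|\leq e^{-(a-T)}$, on which $\zeta\leq a+T+O(1)$. This interval lies in $I'$, and within $O(e^{-(a-T)})$ of $S$. So Lemma \ref{l-stable} gives $\zeta\geq a-T-O(1)$ on $J'$. Hence $J'\subset Z_a$.

Thus $Z_a$ has density $\succ1$ in an interval centered at $\eta$. By the Hardy--Littlewood maximal inequality, the set of such $\eta$ has measure $O(|Z_a|)$. Each $\eta'$ has only one value of $\zeta$, so it lies in at most $4T+1$ of the sets $Z_a$. Therefore $\sum_a|Z_a|\prec T|I'|$, which proves \eqref{e-claim}.

For each integer $a\geq0$, let $\cI_a$ be the partition of $[0,1)$ into dyadic intervals with length in $(e^{-a}/2,e^{-a}]$. These partitions are nested. For $I\in\cI_a$, let $I^+$ be its closed $De^{-a}$-neighborhood, and put $Y_a=e^a|R_a\cap I^+|$ on $I$. Then $Y_a$ is $\cI_a$-measurable, and
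\[
\Psi(v_0\mn_\eta)\leq Y(\eta):=\sum_aY_a(\eta)\qquad\text{for }\eta\in S .
\]
For each $a$, the intervals $I^+$ have bounded overlap. So \eqref{e-claim} gives a universal constant $A$ such that, for all $a_0$,
\[
\mathbb E\Big[\sum_{a\geq a_0}Y_a\ \Big|\ \cI_{a_0}\Big]\leq AT ,
\]
where the expectation is with respect to Lebesgue measure on $[0,1)$. Conditioning successively, we get
\[
\mathbb E[Y^m]\leq m!\sum_{a_1\leq\dots\leq a_m}\mathbb E[Y_{a_1}\cdots Y_{a_m}]\leq m!\,(AT)^m .
\]
Hence $\mathbb E[e^{Y/(2AT)}]\leq2$, and Markov's inequality completes the proof.
\end{proof}

\subsection{Estimates for segments with few returns}
For a function $u$ on $X$, put
\[
\cE u(v)=\frac1{sT}\sum_{a=0}^s\sum_{j=0}^T\int_{\fB_{1/2}}|u(v\ma_a\beta\ma_j)-u(v)|\,d\beta .
\]

\begin{proposition}\label{p-few}
There is a universal $c_1>0$ with the following property. If $\Psi(v)\leq c_1s$, then every continuous $u\geq0$ on $X$ satisfies
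\[
u(v)\prec\frac{\|u\|_1}{sT}+\cE u(v).
\]
\end{proposition}

\begin{proof}
Let $\cA$ be the set of integers $a\in[3T,s]$ such that $\dist(\omega_v(a),\gamma\omega_v(b))>1$ for all integers $b\in[3T,a]$ and all $\gamma\neq1$. If an integer $a\in[3T,s]$ is not in $\cA$, then by \eqref{e-horo} the geodesic $\omega_{v\mn_\eta}$ returns at time $a$ whenever $|\eta|\leq e^{-a}$. Such an $a$ contributes at least $2$ to $\Psi(v)$. So $\#\cA\geq s/2$ if $c_1\leq\frac12$.

For $a\in\cA$, let $B_a\subset\HH$ be the open ball of radius $\frac12$ around $\omega_v(a)$. These balls project to disjoint embedded balls in $X$. Let $\Omega\subset T^1X$ be the set of unit vectors based in them, and let $\mu$ be the Haar measure on $T^1X$. Then $\mu(\Omega)\asymp s$. Each vector of $\Omega$ has a unique lift $v'=v\ma_a\beta$ with $a\in\cA$ and $\beta\in\fB_{1/2}$. We call $a$ its \emph{index}.

Let $\phi$ be the time-$n_0$ map of the geodesic flow, and put $m=\lfloor T/n_0\rfloor$. For almost every $v'\in\Omega$ there is a least $n(v')\geq1$ with $\phi^{n(v')}v'\in\Omega$. Let $W$ be the set of $v'\in\Omega$ with $n(v')\leq m$. Let $W^-\subset W$ be the subset on which the index of $\phi^{n(v')}v'$ is at most the index of $v'$.

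The first return map, followed by reversal of the vector, is a measure-preserving involution of $W$. It exchanges the two indices. Hence
\[
\mu(W)\leq2\mu(W^-).
\]

The vectors $v\ma_a\beta$ for which $\beta$ satisfies (E1) or (E2) have measure at most $\mu(\Omega)/8$. Let $v'=v\ma_a\beta\in W^-$ be any other vector, and put $j=n_0n(v')\leq T$. Then $\omega_{v'}(j)\in\gamma B_b$ for some $b\in\cA$ with $b\leq a$. Since (E2) fails, $\gamma\neq1$. Since (E1) fails, the forward endpoint of $\omega_{v'}$ is $v(\eta)$ with $|\eta|\leq De^{-a}$.

The rays $t\mapsto\omega_{v'}(t)$ and $t\mapsto\omega_{v\mn_\eta}(a+t)$ are asymptotic. They start at distance at most $D+\frac12$, and this distance does not increase. Also $\dist(\omega_v(b),\omega_{v\mn_\eta}(b))\leq D$. Therefore
\[
\dist\big(\omega_{v\mn_\eta}(a+j),\gamma\omega_{v\mn_\eta}(b)\big)\leq2D+1 ,
\]
so $\omega_{v\mn_\eta}$ returns at time $a+j$. For uniform $\beta$, the variable $e^a\eta$ has bounded density. Summing over $a$ gives
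\[
\mu(W^-)\leq\tfrac18\mu(\Omega)+C\Psi(v).
\]
For small $c_1$ we conclude that $\Omega'=\Omega\setminus W$ has measure $\mu(\Omega')\geq\frac12\mu(\Omega)\succ s$.

The sets $\Omega',\phi\Omega',\dots,\phi^m\Omega'$ are pairwise disjoint. So
\[
\|u\|_1\geq\sum_{n=0}^m\int_{\Omega'}u(\phi^nv')\,dv'\geq(m+1)\,\mu(\Omega')\,u(v)-sT\,\cE u(v).
\]
Since $(m+1)\mu(\Omega')\succ sT$, the proposition follows.
\end{proof}

Let $\cG=\{v\in\Gamma\backslash G;\ \Psi(v)\leq c_1s\}$. Taking $u=1$ in Proposition \ref{p-few}, we obtain a universal constant $C_2$ such that
\begin{equation}\label{e-empty}
\cG=\emptyset\qquad\text{if}\qquad sT\geq C_2\,g .
\end{equation}

\subsection{Estimates of $K_t$}
The two cases combine as follows.

\begin{lemma}\label{l-main}
For $s,T$ as in \eqref{e-sT} and every nonnegative $u\in L^2(X)$,
\[
\|K_su\|_2^2\prec\big(e^{-cs/T}+s^2e^{-cT}\big)\|u\|_2^2+\int_\cG\int_{\fB_1}u(v\beta)^2\,d\beta\,dv .
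\]
\end{lemma}

\begin{proof}
Define $k'$ in the same way as $k_s$, but using only simple segments along which $\inj\geq e^{-T/20}$. Let $K'$ be its operator.

Any other simple segment of length $s$ has, for some integer $j\in[1,s-1]$, a point at time $j$ whose unit neighborhood lies in $X(\iota)$ with $\iota=Ce^{-T/20}$. This follows from \eqref{e-lip}. Hence, as kernels,
\[
0\leq K_s-K'\prec\sum_{j=1}^{s-1}P_j\,\one_{X(\iota)}\,P_{s-j}.
\]
One of $j$ and $s-j$ is at least $s/2$. So Lemma \ref{l-thin}, with $R=T/40$, gives $\|K_s-K'\|\prec se^{-cT}$.

By Cauchy--Schwarz and the symmetry of $k'$,
\[
\|K'u\|_2^2\prec\int_Xu(x)^2\int_\HH k'(x,y)\,dy\,dx .
\]
Suppose $k'(x,y)>0$ and $\dist(x,x')<1$. Then $|\dist(x',y)-s|\leq3$, and the unit vector at $x'$ pointing to $y$ belongs to $\cS$. Using polar coordinates around $x'$ and averaging over $x'$, we get
\[
\|K'u\|_2^2\prec\int_{\Gamma\backslash G}u(v)^2\int_{\fB_1}\one_\cS(v\beta)\,d\beta\,dv .
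\]

Let $\cS'=\cS\cap\{\Psi>c_1s\}$. For $\eta\in[0,1)$ we have $\fB_1\mn_{-\eta}\subset\fB_2$. So Proposition \ref{p-many} gives, for every $v$,
\[
\int_{\fB_1}\one_{\cS'}(v\beta)\,d\beta\leq\int_{\fB_2}\int_0^1\one_{\cS'}(v\beta\mn_\eta)\,d\eta\,d\beta\prec e^{-cs/T}.
\]
The rest of $\cS$ projects into $\cG$. Its contribution is at most the last term in the statement, after changing variables and using $\fB_1^{-1}=\fB_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-nash}]
We may assume that $f\geq0$ is continuous. Let $0<\delta\leq\frac1{20}$, and put $s=\lfloor\delta^2t\rfloor$ and $T=\lfloor\delta s\rfloor$. Then \eqref{e-sT} holds when $t$ is large in terms of $\delta$.

Put $u=P_{t-s}f$. By \eqref{e-sub} we have $K_tf\leq C_1K_su$. Also $\|u\|_1\prec\|f\|_1$ and $\|u\|_2\prec\|f\|_2$. Lemma \ref{l-slow} and Minkowski's inequality give
\[
\|\cE u\|_{L^2(\Gamma\backslash G)}\prec(s/t)^{1/2}\|f\|_2\leq\delta\|f\|_2 .
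\]
Multiply the inequality in Proposition \ref{p-few} by $u(v)$ and integrate over $\cG$. This gives the second moment bound
\[
\int_\cG u(v)^2\,dv\prec\frac{\|f\|_1^2}{sT}+\delta\|f\|_2^2 .
\]
By Lemma \ref{l-slow}, the last term in Lemma \ref{l-main} obeys the same bound. Therefore
\[
\|K_tf\|_2^2\prec\big(e^{-c/\delta}+s^2e^{-cT}+\delta\big)\|f\|_2^2+\frac{\|f\|_1^2}{\delta^5t^2}.
\]
Choose $\delta$ small in terms of $\theta$, and then $t_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-norm}]
Let $s\geq A\sqrt g$ be an integer, where $A$ is a large universal constant. Put $T=\lceil\max\{C_2g/s,\sqrt s\}\rceil$. Then \eqref{e-sT} holds, and $\cG=\emptyset$ by \eqref{e-empty}. Lemma \ref{l-main} gives
\begin{equation}\label{e-norm}
\|K_t\|\leq C_3\exp\big(-c_3\min\{t^2/g,\sqrt t\}\big)
\end{equation}
for $t=s$, with universal $C_3,c_3>0$. After adjusting these constants, \eqref{e-norm} holds for all real $t\geq1$. Indeed, for $t\geq A\sqrt g+2$ we apply \eqref{e-sub} with one factor of length $\lfloor t\rfloor-1$. For smaller $t$ we use $\|K_t\|\prec1$.

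Choose a universal $B\geq1$ such that $C_1C_3\exp(-c_3\sqrt B\,g^{1/3})\leq\exp(-g^{1/3})$ for all $g\geq2$. If $t\leq2Bg^{2/3}$, then $\sqrt t\succ t/g^{1/3}$, and \eqref{e-norm} gives the claim. Otherwise, write $t$ as a sum of $m$ numbers in $[Bg^{2/3},2Bg^{2/3}]$. By \eqref{e-sub} and \eqref{e-norm},
\[
\|K_t\|\leq e^{-mg^{1/3}}\leq e^{-t/(2Bg^{1/3})}.\qedhere
\]
\end{proof}

\subsection{Finish of the proof}
\begin{proof}[Proof of Theorem \ref{t-window}]
Fix $x\in X$, and put $F_t=K_t(x,\cdot)$. Then $\|F_t\|_1\prec1$, and $F_{2t}\leq C_1K_tF_t$ by \eqref{e-sub}. Proposition \ref{p-nash}, with $\theta=1/(8C_1)$, gives a universal $t_0\geq1$ such that
\[
\|F_{2t}\|_2\leq\tfrac18\|F_t\|_2+\frac Ct\qquad(t\geq t_0).
\]
For $t_0\leq t\leq2t_0$, Lemma \ref{l-inj} gives $\|F_t\|_2^2\leq\|F_t\|_1\|F_t\|_\infty\prec1+1/\inj(x)$. Iterating, we obtain
\begin{equation}\label{e-F}
\|F_t\|_2^2\prec\frac1{t^2}+\frac1{t^6}\Big(1+\frac1{\inj(x)}\Big)\qquad(t\geq t_0).
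\end{equation}

Let $L\geq L_0$, where $L_0\geq4t_0$ is a large universal constant. By \eqref{e-sub},
\[
K_L(x,x)\prec\langle F_{L/4},K_{L/2}F_{L/4}\rangle\leq\|K_{L/2}\|\,\|F_{L/4}\|_2^2 .
\]
Put $X_L=\{x\in X;\ \inj(x)\geq e^{-L}\}$. Combining \eqref{e-F}, Lemma \ref{l-inj} and Proposition \ref{p-norm} gives
\begin{equation}\label{e-trace}
\int_{X_L}K_L(x,x)\,dx\prec\frac g{L^2}\,e^{-c\Phi_g(L)} .
\end{equation}

Now let $\alpha$ be a simple closed geodesic with length in $(L,L+1]$, represented by a primitive element $\gamma\in\Gamma$. Let $x\in\HH$ be at distance less than $\frac12$ from a point $z$ on the axis of $\gamma$. The segment of length $L$ in the middle of $[z,\gamma z]$ is simple. Its endpoints are at distance less than $1$ from $x$ and $\gamma x$. Hence $k_L(x,\gamma x)=e^{-L}$.

The geodesic $\alpha$ is not contained in a collar, so it has a point where $\sinh\inj>1$. By \eqref{e-lip}, the point $x$ therefore projects into $X_L$. The set of these $x$ has area at least $L$ in $\langle\gamma\rangle\backslash\HH$. Unfolding the sum over the conjugacy class of $\gamma$, we see that $\alpha$ contributes at least $Le^{-L}$ to the integral in \eqref{e-trace}. Distinct geodesics give distinct conjugacy classes, so
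\[
\big(N^s(X,L+1)-N^s(X,L)\big)\,Le^{-L}\prec\frac g{L^2}\,e^{-c\Phi_g(L)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-1}]
Part (2) is Proposition \ref{p-low}. For Part (1), we may assume that $c\leq\frac14$ in Theorem \ref{t-window} and that $L_0$ is an integer. By \eqref{e-buser}, there are $O(g)$ simple closed geodesics of length at most $L_0$. Hence
\[
N^s(X,L)\prec g+g\sum_{L_0\leq j\leq L}\frac{e^{j-c\Phi_g(j)}}{j^3}.
\]
The function $\Phi_g$ is $2$-Lipschitz, so $j-c\Phi_g(j)$ increases at rate at least $\frac12$. The right side is therefore $O(ge^{L-c\Phi_g(L)}/L^3)$ for all $L\geq1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
\bibitem{Doz} B. Dozier, \emph{The birthday paradox for non-backtracking walks on regular graphs}, preprint.
\bibitem{DS} B. Dozier and J. Sapir, \emph{Counting geodesics on expander surfaces}, arXiv:2304.07938.
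\bibitem{HSWX} Y. He, Y. Shen, Y. Wu and Y. Xue, \emph{Non-simple systoles on random hyperbolic surfaces for large genus}, arXiv:2308.16447.
\bibitem{Huang} G. Huang, \emph{The shortest figure-eight geodesics on random hyperbolic surfaces}, arXiv:2611.28633.
\bibitem{Iwa} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{Kac} M. Kac, \emph{On the notion of recurrence in discrete stochastic processes}, Bull. Amer. Math. Soc. \textbf{53} (1947).
\bibitem{Kha} R. Z. Khas'minskii, \emph{On positive solutions of the equation $\mathfrak Au+Vu=0$}, Theory Probab. Appl. \textbf{4} (1959).
\bibitem{LW} M. Lipnowski and A. Wright, \emph{Towards optimal spectral gaps in large genus}, Ann. Probab. \textbf{52} (2024).
\bibitem{LT} F. Luo and S. P. Tan, \emph{A dilogarithm identity on moduli spaces of curves}, J. Differential Geom. \textbf{97} (2014).
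\bibitem{LPS} R. Lyons, Y. Peres and O. Schramm, \emph{Markov chain intersections and the loop-erased walk}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{39} (2003).
\bibitem{McS} G. McShane, \emph{Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. \textbf{132} (1998).
\bibitem{Mirz07} M. Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. \textbf{167} (2007).
\bibitem{Mirz08} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. \textbf{168} (2008).
\bibitem{Mirz13} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013).
\bibitem{MP} M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. \textbf{94} (2019).
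\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958).
\bibitem{NWX} X. Nie, Y. Wu and Y. Xue, \emph{Large genus asymptotics for lengths of separating closed geodesics on random surfaces}, J. Topol. \textbf{16} (2023).
\bibitem{PT} A. Papadopoulos and G. Th\'eret, \emph{Shortening all the simple closed geodesics on surfaces with boundary}, Proc. Amer. Math. Soc. \textbf{138} (2010).
\bibitem{Thu} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.
\bibitem{WX} Y. Wu and Y. Xue, \emph{Prime geodesic theorem and closed geodesics for large genus}, arXiv:2209.10415.
\end{thebibliography}

\end{document}
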